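\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Symp}{Symp}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\Tw}{Tw}
\DeclareMathOperator{\Out}{Out}

\begin{document}

\begin{abstract}
For every $n\geq 2$ we construct a simply connected Stein manifold, of finite type and complex dimension $n$, whose compactly supported symplectic mapping class group retracts onto a free group of infinite rank. Keating--Smith found such a manifold for $n=3$, and none exists for $n=1$. For $n=2$ the example is an affine surface in $\bC^3$, and the retraction is an isomorphism. We also obtain the splitting for closed, non-simply connected symplectic manifolds of every dimension $2n\geq 4$.
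\end{abstract}

\title[Infinitely generated symplectic mapping class groups]{Infinitely generated symplectic mapping class groups in every dimension at least four}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

\subsection{Results}

Equip the smooth affine surface
\[
X_2=\{v+vw(z^2-1)=z\}\subset\bC^3
\]
with the K\"ahler form it inherits from $\bC^3$. It is the first member of the following series of examples. We write $\bZ^{*\infty}$ for the free group of countably infinite rank.

\begin{theorem}\label{thm:main}
For every $n\geq2$ there is a finite type Stein manifold $X_n$ of complex dimension $n$, homotopy equivalent to $S^n\vee S^n$, which admits a split injection
\[
\bZ^{*\infty}\longrightarrow\pi_0\Symp_c(X_n).
\]
In particular $\pi_0\Symp_c(X_n)$ is not finitely generated.
\end{theorem}

The range of $n$ is optimal: for $n=1$ the group is the mapping class group of a compact surface, which is finitely generated. For $n\geq3$ the boundary of $X_n$ is also simply connected, so $\pi_0\Diff_c(X_n)$ is finitely generated \cite{Ku}. In the lowest dimension we determine the whole group.

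\begin{theorem}\label{thm:surface}
There is an isomorphism $\pi_0\Symp_c(X_2)\cong\bZ^{*\infty}$.
\end{theorem}

If a fundamental group is allowed, the splitting also occurs for closed manifolds.

\begin{theorem}\label{thm:closed}
There is a closed symplectic four-manifold $M$ such that, for every closed simply connected symplectic manifold $W$ (a point included), $\bZ^{*\infty}$ split injects into $\pi_0\Symp(M\times W)$.
\end{theorem}

We do not know whether a closed \emph{simply connected} symplectic manifold can have infinitely generated symplectic mapping class group. Nor do we determine all of $\pi_0\Symp_c(X_n)$ for $n\geq3$.

\subsection{Context}

Keating and Smith \cite{KS} proved that $\bZ^{*\infty}$ split injects into the compactly supported symplectic mapping class group of the conifold smoothing, a Stein threefold. They made the example simply connected by adding a subcritical handle. Xie and Li \cite{XL} extended this to cyclic plumbings of three-dimensional lens spaces. Both proofs use mirror symmetry and Toda's results on threefold flops. To our knowledge, infinite generation was not known for a finite type Stein manifold of any other dimension. Further splitting theorems, including one for type $A$ Milnor fibres in all dimensions, are in \cite{KSW}.

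For closed manifolds, Sheridan--Smith \cite{SS} and Smirnov \cite{Sm} showed that the smoothly trivial \emph{subgroup} of $\pi_0\Symp$ can be infinitely generated. Theorem \ref{thm:closed} concerns the full group. The models for Theorem \ref{thm:surface} are the computations of Gromov \cite{Gr}, Evans \cite{Ev} and Wu \cite{Wu}, whose method we follow in part of its proof.

\subsection{Remarks on the proofs}

Take a Lefschetz fibration with one critical point over a surface whose fundamental group $F$ is free of rank two. Moving the critical value around a loop in $[F,F]\cong\bZ^{*\infty}$ gives a compactly supported symplectomorphism (Section \ref{sec:push}). We kill the fundamental group, and then construct a surjection
\[
\rho:\pi_0\Symp_c(X_n)\longrightarrow[F,F]
\]
which recovers the loop. Any surjection onto a free group splits.

For $n=2$, the map $\rho$ records the motion of an exceptional sphere along a divisor at infinity (Section \ref{sec:surface}). For $n\geq3$ we kill $F$ by subcritical handles, as in \cite{KS}. A partially wrapped Fukaya category, computed in Section \ref{sec:category}, still remembers the universal cover. In Section \ref{sec:main} we lift autoequivalences to that cover and read off $\rho$ from $K$-theory. The use of equivariant structures on rigid objects of Fukaya categories is due to Seidel \cite{Se}. Theorem \ref{thm:closed} is more elementary, and rests on Mess's description of the genus two Torelli group \cite{Me}.

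\section{Pushing a critical value}\label{sec:push}

Let $\Sigma$ be a compact connected Riemann surface with non-empty boundary, let $p$ be an interior point, and put $F=\pi_1(\Sigma,p)$. Call a smooth function $\Sigma\to\bC$ \emph{simple} if it has exactly one zero, lying in the interior, near which it is holomorphic with non-zero derivative. Fix a simple function $f_0$ vanishing at $p$.

\begin{lemma}\label{lem:loop}
For every $\gamma\in[F,F]$ there is a smooth loop $f_t$ of simple functions, based at $f_0$ and equal to $f_0$ near $\partial\Sigma$, whose zeros $p_t$ trace out $\gamma$.
\end{lemma}

\begin{proof}
Choose an isotopy $h_t$ of $\Sigma$, supported in the interior and holomorphic near $p$, such that $h_t(p)$ represents $\gamma$ and $h_1=\id$ near $p$. Put $f'_t=f_0\circ h_t^{-1}$. Then $f'_1/f_0$ is a map $\Sigma\to\bC^*$, equal to $1$ near $p$ and near $\partial\Sigma$. Its winding number along an arc with ends on $\partial\Sigma$ counts the zeros of the $f'_t$ on that arc. Up to sign this is the intersection number of the arc with $\gamma$, which vanishes. Hence $f'_1=e^\eta f_0$, with $\eta$ zero near $\partial\Sigma$ and constant near $p$. Follow the path $f'_t$ by the path $e^{(1-t)\eta}f_0$.
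\end{proof}

Let $Q$ be a non-degenerate quadratic form on $\bC^n$, with $n\geq2$, and give $\Sigma\times\{|y|\leq2\}\subset\Sigma\times\bC^n$ an exact K\"ahler form $d\theta$. Fix a cut-off function $\kappa(y)$, equal to $1$ for $|y|\leq\frac12$ and to $0$ for $|y|\geq1$. Consider the loop of hypersurfaces
\begin{equation}\label{eq:Zt}
Z_t=\big\{(z,y)\ :\ Q(y)=\epsilon f_0(z)+\epsilon\kappa(y)\big(f_t(z)-f_0(z)\big)\big\}.
\end{equation}
They agree near the boundary, and $Z_t\to\Sigma$ has a single critical point, lying over $p_t$.

\begin{lemma}\label{lem:monodromy}
For small $\epsilon>0$ all the $Z_t$ are symplectic. There is a smooth family of symplectomorphisms $\iota_t:Z_0\to Z_t$, with $\iota_0=\id$, equal to the identity near the boundary.
\end{lemma}

\begin{proof}
Let $G$ be the difference of the two sides of the equation. It suffices to show that $|\bar\partial G|<|\partial G|$ along $Z_t$ \cite{Do}. Everywhere $\bar\partial G=O(\epsilon)$. Where $|y|\geq\frac12$, the norm $|\partial G|$ is bounded below. Where $|y|\leq\frac12$ and $z$ is near $p_t$, the function $G$ is holomorphic and $\partial_zG\neq0$. At the remaining points $|f_t(z)|$ is bounded below, so the equation gives $|\partial G|\geq c\sqrt\epsilon$ for some $c>0$.

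Now trivialise the family smoothly, by the identity near the boundary. The pullbacks of $\theta$ agree near the boundary, so Moser's argument gives $\iota_t$.
\end{proof}

We write $\phi_\gamma=\iota_1$, a symplectomorphism of $Z_0$ supported in the interior.

\section{The affine surface}\label{sec:surface}

\subsection{A compactification}

In this section $X=X_2$. Putting $u=1+w(z^2-1)$, its equation becomes $uv=z$.

Let $Y$ be the blow-up of $\bP^1_z\times\bP^1_u$ at $(0,0)$, $(1,1)$ and $(-1,1)$, with exceptional curves $E_0,E_+,E_-$. Let $D_0$ and $D_\pm$ be the proper transforms of $\{u=0\}$ and $\{z=\pm1\}$, and let $H=\{u=\infty\}$ and $V=\{z=\infty\}$. Let $D$ be the union of these five curves. The functions $z$, $v=z/u$ and $w=(u-1)/(z^2-1)$ identify $Y\setminus D$ with $X$. In homology,
\begin{equation}\label{eq:classes}
E_0=H-D_0,\qquad E_\pm=V-D_\pm.
\end{equation}
Write $D_i^\circ$ for $D_i$ minus the nodes of $D$. Thus $D_\pm^\circ\cong\bC^*$ and $D_0^\circ=\bC\setminus\{\pm1\}$. We take $F=\pi_1(D_0^\circ,0)$.

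\begin{lemma}\label{lem:homotopy}
$X$ is homotopy equivalent to $S^2\vee S^2$.
\end{lemma}

\begin{proof}
Over $z\neq\pm1$, the surface is a conic bundle with one nodal fibre, so this open set has fundamental group $F$. The meridians of the reduced fibres $E_\pm\cap X$ represent, up to conjugacy, the two generators of $F$. So $X$ is simply connected. It has the homotopy type of a $2$-complex, and Euler characteristic $\chi(Y)-\chi(D)=3$.
\end{proof}

Call a function $\psi$ on a complex manifold a \emph{Stein potential} if it is exhausting and strictly plurisubharmonic, with compact critical locus. The group $\pi_0\Symp_c$ of the form $dd^c\psi$ does not depend on the Stein potential (\cite[Section 2]{Ev}; see also \cite[Chapter 11]{CE}). The identification is by conjugation with Liouville flows and Moser isotopies. So corresponding elements are joined by a path $\phi_s\in\Symp_c(dd^c\psi_s)$, supported in a fixed compact set. In the examples below the critical locus is semi-algebraic, so there are finitely many critical values.

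The divisor $D_0+D_++D_-+a(H+V)$ is ample for large $a$. Take a section $s$ defining a very ample multiple, and put $\psi_D=-\log\|s\|^2$ for a Fubini--Study metric. Then $dd^c\psi_D$ extends to a K\"ahler form on $Y$, and $e^{\psi_D}$ is a Stein potential on $X$.

\subsection{Exceptional spheres}

Call an almost complex structure $J$ on $X$ \emph{admissible} if it equals the standard one $J_0$ outside a compact set, and is tamed by $dd^c\psi$ for some strictly plurisubharmonic $\psi$. Such a $J$ extends to $Y$. For fixed $\psi$, these structures form a weakly contractible space. In families, we always keep the compact set fixed.

\begin{lemma}\label{lem:spheres}
For admissible $J$, each class $E_i$ contains a unique $J$-holomorphic sphere $E_i(J)$. It is embedded, varies smoothly with $J$, and meets $D$ transversally in a single point $e_i(J)\in D_i^\circ$. The three spheres are disjoint.
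\end{lemma}

\begin{proof}
Choose $C$ so that $\psi_D<C-1$ wherever $J\neq J_0$. Choose $\delta>0$ so that $|\delta\psi|<\frac12$ on $\{\psi_D\leq C+2\}$. On that set take a regularised maximum of $\delta\psi$ and $\psi_D-C$, and extend it by $\psi_D-C$. This is a potential for a K\"ahler form on $Y$ which tames $J$. Thus Gromov compactness applies.

Consider a stable map in class $E_i$. The curves $H$ and $V$ have square zero, so they meet every component non-negatively. Since $E_i\cdot H=E_i\cdot V=0$, all these intersection numbers vanish. Each component of $D$ has positive intersection with $H$ or $V$, so no non-constant component of the stable map lies in $D$. None lies in $X$, by exactness. Each therefore meets $D$ positively. As $E_i\cdot D=1$, there is just one, and it is simple.

It is embedded by adjunction, and hence regular by automatic transversality \cite{MS}. Uniqueness and disjointness follow from positivity of intersections. Existence is open and closed along a path from $J_0$ to $J$.
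\end{proof}

Given $\phi\in\Symp_c(X)$, join $J_0$ to $\phi_*J_0$ by a path $J_t$ of tame admissible structures. Since $e_i(\phi_*J)=e_i(J)$, the paths $e_i(J_t)$ are loops, and
\[
\rho(\phi)=[e_0(J_t)]\in F
\]
defines a homomorphism on $\pi_0\Symp_c(X)$. By continuity, it is compatible with changes of Stein potential.

\begin{lemma}\label{lem:nullhomologous}
Each loop $e_i(J_t)$ is null-homologous in $D_i^\circ$. In particular $\rho$ takes values in $[F,F]$.
\end{lemma}

\begin{proof}
The spheres $E_i(J_t)$ sweep out a $3$-cycle $\mathcal E$ in the mapping torus $Y_\phi$, which contains $\nu\times S^1$ for a neighbourhood $\nu$ of $D$. Since $H_3(Y)=0$, a class in $H_3(Y_\phi)$ is determined by its intersection with a fibre. By \eqref{eq:classes}, $\mathcal E$ is homologous to $\Xi\times S^1$, where $\Xi$ is a difference of two components of $D$.

Let $\alpha$ be an arc in $D_i$ joining two nodes. It closes up, through the other components, to a loop $\hat\alpha\subset D$. This loop can be pushed off $\Xi$ inside $\nu$, so $\mathcal E\cdot(\hat\alpha\times S^1)=0$. But $\mathcal E$ meets $D\times S^1$ only in the graph of $e_i(J_t)$. So this number is, up to sign, the intersection number of that loop with $\alpha$. Such arcs detect $H_1(D_i^\circ)$.
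\end{proof}

\begin{proposition}\label{prop:onto}
The image of $\rho$ is $[F,F]$.
\end{proposition}

\begin{proof}
Let $\Sigma\subset\bC\setminus\{\pm1\}$ be a compact deformation retract with $0$ in its interior. Over $\Sigma$, the functions $(z,u,v)$ are coordinates on $\bC^3$. Apply Section \ref{sec:push} with $f_0=z$, $Q=uv$ and the standard form of $\bC^3$. Then $Z_0$ is a compact piece of $\{uv=\epsilon z\}\subset\bC^3$. Rescaling $v$ identifies this surface with $X$, with a different Stein potential. Extend $Z_t$ and $\iota_t$ trivially over the rest of it.

The fibre of $Z_t$ over $p_t$ is $\{uv=\epsilon(1-\kappa)p_t\}$. For small $\epsilon$ it is the union of two symplectic planes, both holomorphic at infinity. Pull back the one along the $v$-axis by $\iota_t$, and take its closure in $Y$. This gives a path of spheres from $E_0$ to $\phi_\gamma^{-1}(E_0)$, which meet $D$ at $p_t$. Choose tame admissible $J_t$, from $J_0$ to $(\phi_\gamma^{-1})_*J_0$, making them holomorphic. Then $e_0(J_t)=p_t$, so $\rho(\phi_\gamma^{-1})=\gamma$.
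\end{proof}

\subsection{Products of punctured spheres}

The following is a variant of Gromov's argument for $\bC^2$.

\begin{lemma}\label{lem:product}
Let $S_1,S_2$ be spheres with finitely many, and at least one, punctures. Let $\sigma_i$ be area forms with infinite area at each puncture, and $\omega=\sigma_1+\sigma_2$. Then $\Symp_c(S_1\times S_2,\omega)$ is connected.
\end{lemma}

\begin{proof}
Let $\phi$ be supported in the interior of $R_1\times R_2$, where $R_i\subset S_i$ is the complement of disjoint open discs about the punctures. Extend the forms $\sigma_i|_{R_i}$ to area forms of equal total area on the closed spheres $\bar S_i$. Join a product complex structure $J_0$ to $\phi_*J_0$ through tame $J_t$, equal to $J_0$ outside a compact subset of the interior of $R_1\times R_2$.

By \cite{Gr}, each $J_t$ has two transverse foliations by spheres. Let $\alpha_t=(\alpha^1_t,\alpha_t^2)$ be the diffeomorphism of $\bar S_1\times\bar S_2$ which takes them to the standard foliations and fixes pointwise the two standard spheres through a chosen pair of punctures. Then $\alpha_0=\id$ and $\alpha_1=\phi^{-1}$. Also $\alpha_t^i(z_1,z_2)=z_i$ for $z_i$ outside a compact subset of $\operatorname{int}R_i$. The pullback by $\alpha_t$ of any product of area forms tames $J_t$.

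For $z_2\notin R_2$, the map $\alpha^1_t(\cdot,z_2)$ lies in the identity component of $\Diff_c(\operatorname{int}R_1)$, and is the identity for $t=0,1$. That component is contractible \cite{ES}. We may therefore alter $\alpha^1_t$, over smaller discs and relative to $t=0,1$, so that it equals $z_1$ when $z_2$ is near a puncture. Do the same with the factors exchanged. The result is a path $\beta_t$ in $\Diff_c(S_1\times S_2)$ from $\id$ to $\phi^{-1}$.

Put $\omega_{s,t}=(1-s)\omega+s\beta_t^*\omega$. Where nothing was altered, this form tames $J_t$. On $R_1\times(S_2\setminus R_2)$ it is the sum of $\sigma_2$ and a form which does not depend on $\sigma_2$ and is positive on the slices $R_1\times\{z_2\}$. So it is non-degenerate there once $\sigma_2$ has been sufficiently enlarged on a compact subset of $S_2\setminus R_2$. The enlargement is harmless: the ends have infinite area, so it is induced by a diffeomorphism fixing $R_2$. Treat $\sigma_1$ in the same way.

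Write $\omega=d\theta$. Moser's argument in $s$, with the compactly supported primitives $\beta_t^*\theta-\theta$, gives compactly supported $m_{s,t}$ with $m_{s,t}^*\omega_{s,t}=\omega$. Then $\beta_tm_{1,t}$ is a symplectic isotopy from $\id$ to $\phi^{-1}m_{1,1}$. Since $\omega_{s,1}=\omega$, the path $m_{s,1}$ is a symplectic isotopy from $\id$ to $m_{1,1}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:surface}}

It remains to show that $\rho$ is injective. Use the form
\[
\omega=dd^ce^{\psi_D}=e^{\psi_D}\big(dd^c\psi_D+d\psi_D\wedge d^c\psi_D\big).
\]
Suppose $\rho(\phi)=1$. By Lemma \ref{lem:nullhomologous}, all three loops $e_i(J_t)$ are then contractible.

Near a compact subset of $D_i^\circ$ we have coordinates $(\zeta,\xi)$, namely $(z,1/v)$ for $i=0$ and $(u,1/w)$ for $i=\pm$. In these, $\psi_D=-b\log|\xi|^2+(\text{smooth})$ with $b>0$. On a graph $\zeta=g(\xi)$ with $|dg|\leq\delta/|\xi|$, the form $e^{-\psi_D}\omega$ is a positive constant times $(b^2+O(\delta)+O(|\xi|))|\xi|^{-2}$ times the area form. So such graphs are symplectic when $\delta$ and $|\xi|$ are small.

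Near $D$, the sphere $E_i(J_t)$ is a graph $\zeta=g_t(\xi)$, where $g_0=g_1$ is constant. Since the loop $g_t(0)$ is contractible, there is a homotopy $g_{t,\tau}$ from $g_t$ to that constant, relative to $t=0,1$. Replace the graph by $\zeta=g_{t,\tau(\xi)}(\xi)$, where $\tau$ rises slowly from $0$ to $1$ as a function of $-\log|\xi|$, starting at a small value of $|\xi|$. We obtain a \emph{compactly supported} isotopy of three disjoint symplectic planes in $X$, from the $E_i\cap X$ to their images under $\phi$.

Since $\omega$ is exact and $H^1_c(\bR^2)=0$, this extends to a compactly supported Hamiltonian isotopy. So we may assume that $\phi$ preserves the planes. The group $\Symp_c(\bR^2)$ is connected, as is the space of compactly supported maps $\bR^2\to Sp(2,\bR)$. So we may assume that $\phi$ fixes the planes and their normal bundles. By the symplectic neighbourhood theorem, we may then assume that $\phi$ is compactly supported in their complement
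\[
U=\{z\neq\pm1,\ u\neq0\}\cong(\bC\setminus\{\pm1\})\times\bC^*.
\]
The function $e^{\psi_D}-\log|u(z^2-1)|^2$ is a Stein potential for $\omega|_U$. Another Stein potential on $U$ is $|z|^2+|z^2-1|^{-2}+|u|^2+|u|^{-2}$, to which Lemma \ref{lem:product} applies. Hence $\Symp_c(U,\omega)$ is connected, and $\phi$ is isotopic to the identity. Thus $\rho$ is an isomorphism onto $[F,F]\cong\bZ^{*\infty}$. \qed

\section{A partially wrapped Fukaya category}\label{sec:category}

In this section and the next, $n\geq3$.

\subsection{Preliminaries}

We use the partially wrapped categories of Ganatra--Pardon--Shende, graded and over $\bC$, and always pass to twisted complexes. For Weinstein manifolds with mostly Legendrian stops, the following are in \cite{GPS1} (Theorems 1.5, 1.13, 1.20 and 1.28, and their corollaries).

\begin{enumerate}
\item[(W1)] $\cW(W,\ff)\otimes\cW(W',\ff')$ is equivalent to the category of $W\times W'$ with the product stop $(\ff\times\mathfrak c')\cup(\ff\times\ff'\times\bR)\cup(\mathfrak c\times\ff')$, where $\mathfrak c,\mathfrak c'$ are the cores. The product of a linking disc with a cocore or a linking disc is a linking disc.
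\item[(W2)] Removing a Legendrian part of the stop has the effect of taking the quotient by its linking discs.
\item[(W3)] Let $W'$ be obtained by attaching a handle to $W$ along a sphere $\Lambda$ disjoint from $\ff$. If the handle is subcritical, the functors $\cW(W,\ff)\leftarrow\cW(W,\ff\sqcup\Lambda)\to\cW(W',\ff)$ are equivalences. If it is critical, $\cW(W',\ff)$ is the homotopy pushout of $\cW(W,\ff\sqcup\Lambda)\leftarrow\cW(T^*\Lambda)\to\bC$, where $\bC$ corresponds to the cocore.
\end{enumerate}

\subsection{Base and fibre}

Let $\Sigma$ be a torus with one boundary component, built from two discs and three bands. The cocores $\ell_1,\ell_2,\ell_3$ of the bands meet $\partial\Sigma$ in the cyclic order $1,2,3,1,2,3$. Put stops $s_1,s_2$ in the two gaps between $3$ and $1$. Put a third stop $s_0$ just after $s_1$, with linking arc $\ell_0$.

By \cite{HKK} (see also \cite{LP}), the arcs $\ell_i$ generate $\cW(\Sigma,\{s_0,s_1,s_2\})$. Their endomorphism algebra is formal, and is the path algebra $A$ of
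\[
\ell_0\xrightarrow{\ t\ }\ell_1\underset{b_1}{\overset{a_1}{\rightrightarrows}}\ell_2\underset{b_2}{\overset{a_2}{\rightrightarrows}}\ell_3,\qquad b_1t=b_2a_1=a_2b_1=0.
\]
The linking arcs of $s_1$ and $s_2$ are exceptional objects. They are given, suppressing shifts, by
\begin{equation}\label{eq:linking}
[\ell_0\xrightarrow{t}\ell_1\xrightarrow{b_1}\ell_2\xrightarrow{a_2}\ell_3]\qquad\text{and}\qquad[\ell_1\xrightarrow{a_1}\ell_2\xrightarrow{b_2}\ell_3].
\end{equation}
Choose the grading of $\Sigma$ so that $|b_1|=|b_2|=2n$ and the other arrows have degree $0$. As the degrees are even, it comes from a trivialisation of $T\Sigma$. The quiver is homotopy equivalent to $\Sigma$. So $F=\pi_1\Sigma$ is free on the two loops $g_1,g_2$, where $g_i$ is formed by $b_i$ and $a_i$.

For the fibre take $T^*S^{n-1}$, stopped at the boundary $\mathfrak s$ of one cotangent fibre. By \cite[Theorem 1.1]{GPS2}, its category is described by sheaves on $S^{n-1}$ which are locally constant away from one point. Thus it is generated by a graded Kronecker quiver $\cK$ whose arrows are a basis of $H_*(S^{n-2})$:
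\[
P_0\underset{c}{\overset{e}{\rightrightarrows}}P_1,\qquad |e|=0,\quad|c|=2-n.
\]
Here $P_1$ is a cotangent fibre, and the linking disc is $N=\Cone(e)$. We have $\Hom^*(N,N)=\bC[\eta]/\eta^2$, where $\eta$ has degree $3-n$ and is the composite $N\to P_0[1]\xrightarrow{c}P_1[1]\to N[1]$.

\subsection{The manifold $X_n$}

Give $W=\Sigma\times T^*S^{n-1}$ the product stop $\ff$ formed from $\{s_1,s_2\}$ and $\mathfrak s$. Attach a critical handle along $\Lambda=\{s_0\}\times S^{n-1}$, and call the result $Z$. Then $\pi_1Z=F$.

Next attach two $2$-handles to $Z$, along isotropic circles disjoint from $\ff$ which represent $g_1$ and $g_2$. They are subcritical. The framings of each circle form a torsor over $\pi_1U(n-2)=\bZ$, and we choose the one for which the trivialisation of the canonical bundle extends. Let $X_n$ be the completion of the result. It is Weinstein, hence Stein \cite{CE}. It is simply connected, as is its boundary. Its reduced homology is $\bZ^2$ in degree $n$, so $X_n\simeq S^n\vee S^n$.

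Define a directed graded category $B$ with seven objects $T$ and $L_i^j$, for $i=1,2,3$ and $j=0,1$. The $L^j_i=\ell_i\otimes P_j$ span a full subcategory of $A\otimes\cK$. The object $T$ is exceptional and receives no morphisms from the others. Finally $B(T,L_i^j)=A(\ell_0,\ell_i)$, with $e$ acting as the identity and $c$ as zero. We write $t$ also for the arrow $T\to L_1^0$.

The objects $T,L_1^1,L_2^1,L_3^1$ span a copy of $A$. Let $\Delta_1,\Delta_2$ be the exceptional complexes \eqref{eq:linking} in this copy, and put
\[
N_i=\ell_i\otimes N=\Cone(e:L_i^0\to L_i^1).
\]

\begin{proposition}\label{prop:category}
There are equivalences $\cW(X_n,\ff)\simeq\cW(Z,\ff)\simeq\Tw B$. The object $T$ is the cocore of the handle attached along $\Lambda$. The objects $N_1,N_2,N_3,\Delta_1,\Delta_2$ are linking discs of $\ff$.
\end{proposition}

\begin{proof}
The first equivalence is (W3). The product stop formed from all three $s_i$ is the union of $\ff\sqcup\Lambda$ and $\{s_0\}\times\mathfrak s\times\bR$. So by (W1) and (W2),
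\[
\cW(W,\ff\sqcup\Lambda)\simeq(A\otimes\cK)/(\ell_0\otimes N),\qquad\cW(T^*\Lambda)\simeq\cK/N\simeq\bC[c].
\]
The functor from the second category to the first is the K\"unneth functor $\ell_0\otimes-$. The functor $\bC[c]\to\bC$ kills $c$, for degree reasons. By (W3), $\cW(Z,\ff)$ is therefore the homotopy pushout of
\[
A\otimes\cK\xleftarrow{\ \ell_0\otimes-\ }\cK\longrightarrow\bC,\qquad e\mapsto1,\quad c\mapsto0.
\]
The subcategory $\ell_0\otimes\cK$ is full and receives no morphisms from the $L_i^j$. The $\cK$-module $\Hom(\ell_0\otimes-,L_i^j)=A(\ell_0,\ell_i)\otimes\cK(-,P_j)$ is a sum of representable modules. So the pushout replaces this subcategory by one exceptional object, and this module by $A(\ell_0,\ell_i)$. That is the category $B$. The statement about linking discs follows from (W1).
\end{proof}

\subsection{Weights}

Let $\Gamma=F\times\langle q\rangle\cong F\times\bZ$. Give $b_1,b_2,c$ the \emph{weights} $g_1,g_2,q$, and all other arrows weight $1$. Weights multiply along paths, and the relations of $B$ are homogeneous. We will use two facts, both immediate from the definitions.
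\begin{enumerate}
\item[(B1)] The degree of a path is the image of its weight under the homomorphism $g_i\mapsto2n$, $q\mapsto2-n$.
\item[(B2)] Each morphism space of $B$ has dimension at most one in each degree.
\end{enumerate}

The $F$-part of the weight is geometric. Floer complexes between simply connected Lagrangians in $W$ or $Z$ split according to homotopy classes of chords, so are graded by $F$ once base paths are chosen. The functors used above are defined by counting holomorphic curves and inverting continuation maps, and so respect this splitting. Hence $\cW(Z,\ff)\simeq\Tw B$ respects the $F$-gradings.

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

\subsection{Lifting rigid objects}

Let $\tilde B$ be the covering category of $B$. Its objects are pairs $(g,L)$ with $g\in\Gamma$, and its morphisms $(g,L)\to(h,L')$ are the elements of $B(L,L')$ of weight $g^{-1}h$. The group $\Gamma$ acts on it by left translation. A \emph{lift} of $M\in\Tw B$ is a twisted complex $\tilde M$ over $\tilde B$ whose image is isomorphic to $M$. Given lifts, we have a decomposition by weights
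\[
\Hom^*(M,M')=\bigoplus_{g\in\Gamma}\Hom^*(\tilde M,g\tilde M').
\]
The generators have standard lifts $(1,L)$. These give lifts $\tilde N_i$, and lifts $\tilde\Delta_k$ containing $(1,L_1^1)$.

Call $M$ \emph{rigid} if $\Hom^1(M,M)=0$. Part (ii) of the next lemma iterates a standard argument for $\bZ$-gradings; compare \cite{AO,Se}, and \cite{Fr} for lifts of quiver representations to universal covers.

\begin{lemma}\label{lem:lift}
\begin{enumerate}
\item[(i)] In a connected algebraic family of rigid twisted complexes with fixed multiplicity spaces, all members are isomorphic.
\item[(ii)] Every rigid object has a lift.
\item[(iii)] If $\Hom^0(M,M)$ is a local ring, any two lifts of $M$ differ by a translation. The same holds for the $F$-grading alone.
\end{enumerate}
\end{lemma}

\begin{proof}
As $B$ is directed, every object has the form $(\bigoplus_LV_L\otimes L,\delta)$, with finite-dimensional graded spaces $V_L$ and $\delta$ strictly triangular. The possible $\delta$ form an affine scheme. The group $G$ of degree zero automorphisms of $\bigoplus V_L\otimes L$ acts on it. If $\delta$ is rigid, the derivative of the orbit map surjects onto the Zariski tangent space, so the orbit is open. This proves (i).

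For (ii), first consider a $\bZ$-grading on a finite directed category, and the corresponding action of $\bC^*$. By (i), the stabiliser of $\delta$ in $G\rtimes\bC^*$ surjects onto $\bC^*$. So it contains a one-parameter subgroup mapping onto $\bC^*$ with some degree $r\geq1$. After conjugating, this subgroup lies in the Levi factor, which is the product of $\bC^*$ with the graded automorphism groups of the $V_L$. It then grades the $V_L$ by $\frac1r\bZ$, making $\delta$ homogeneous. The complex splits according to classes in $\frac1r\bZ/\bZ$. Translating each summand makes the grading integral.

Refining the lower central series gives normal subgroups $\Gamma=\Gamma_0\supset\Gamma_1\supset\cdots$ with infinite cyclic quotients and trivial intersection. A lift of $M$ to $\tilde B/\Gamma_k$ is rigid, because its endomorphisms are a summand of those of $M$. So by induction $M$ lifts to every $\tilde B/\Gamma_k$, with $m=\sum\dim V_L$ unchanged.

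For such a lift, form a graph on a homogeneous basis of $\bigoplus V_L$. It has an edge for each path in $B$ which occurs in a matrix entry of $\delta$, labelled by the weight of that path. The product of labels around any cycle lies in $\Gamma_k$. Around a simple cycle, it is a product of at most $m$ weights of $B$ and their inverses. These products form a finite set independent of $k$, so for large $k$ they are all trivial. Then $M$ lifts to $\tilde B$.

For (iii), split an isomorphism between the images of two lifts, and its inverse, into homogeneous components. The identity is then a sum of composites $f'f$ with $f,f'$ homogeneous. One of these is invertible, because the ring is local. Since $M$ is indecomposable, that $f$ is an isomorphism.
\end{proof}

\subsection{Lifting autoequivalences}

\begin{proposition}\label{prop:functor}
Let $\Phi$ be an $A_\infty$-autoequivalence of $\Tw B$ with $\Phi N_i\cong N_i$ for $i=1,2,3$. There is a weight-preserving autoequivalence $\Psi$ such that $\Psi\tilde N_i\cong\tilde N_i$, and $\Psi M\cong\Phi M$ for every rigid $M$.
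\end{proposition}

\begin{proof}
The images under $\Phi$ of the seven generators are exceptional, so we may choose lifts of them. Through $\Phi$, these define a new system of weights on $B$. Every path is homogeneous for it, by (B2). We adjust the lifts so that the new weights equal the old.

Translate the lift of $\Phi L_i^0$ so that $e:L_i^0\to L_i^1$ has new weight $1$. The cone of $\Phi(e)$ is then a lift of $\Phi N_i\cong N_i$. By Lemma \ref{lem:lift}(iii), translating the lifts of $\Phi L_i^0$ and $\Phi L_i^1$ together makes it isomorphic to $\tilde N_i$.

Let $\beta$ be a non-zero path in $A$ from $\ell_i$ to $\ell_k$, possibly of length zero, with $i\geq1$. In
\[
\Hom^*(N_i,N_k)=A(\ell_i,\ell_k)\otimes\bC[\eta]/\eta^2,
\]
the line spanned by $\beta\otimes\eta$ consists of the elements of its degree which are killed by the radical of $\Hom^*(N_i,N_i)$. So $\Phi$ preserves this line. On the other hand, $\beta\otimes\eta$ is the composite
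\[
N_i\to L_i^0[1]\xrightarrow{\ \beta\otimes c\ }L_k^1[1]\to N_k[1],
\]
whose outer maps have weight $1$ in both systems. Hence $\beta\otimes c$ has the same weight in both systems. Taking $\beta$ of length zero, and then of length one, shows the same for all arrows between the $L_i^j$. Finally, translate the lift of $\Phi T$ so that $t$ has weight $1$.

The endomorphism algebra of these seven lifts has a minimal model whose operations preserve weights. Its underlying algebra is $B$, with the original weights. By (B1) the higher operations vanish. We obtain a weight-preserving $A_\infty$-functor $\Psi$ which agrees with $\Phi$ on the generators and on the cohomology of their morphism spaces. It is an equivalence, and $\Psi\tilde N_i\cong\tilde N_i$.

The composite $\Psi^{-1}\Phi$ is induced by an $A_\infty$-automorphism $\Theta$ of $B$ with $\Theta^1=\id$. Since $B$ has only a binary product, $\Theta_s^d=s^{d-1}\Theta^d$ defines an automorphism for each $s\in\bC$. This family joins the identity to $\Theta$. By Lemma \ref{lem:lift}(i), $\Theta M\cong M$ for rigid $M$.
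\end{proof}

\subsection{The action on $K$-theory}

Let $\phi\in\Symp_c(X_n)$. It is exact, as $X_n$ is simply connected, and we grade it so that it acts trivially at infinity. It then induces an autoequivalence $\Phi$ of $\cW(X_n,\ff)\simeq\Tw B$. Linking discs can be moved off any compact set, so $\Phi$ fixes $N_i$ and $\Delta_k$ up to isomorphism.

Let $\Psi$ be as in Proposition \ref{prop:functor}. By Lemma \ref{lem:lift}(iii), $\Psi\tilde\Delta_k$ is a translate of $\tilde\Delta_k$. The space $\Hom^*(\Delta_k,N_1)$ is one-dimensional and $\Psi$ preserves its weight. So in fact $\Psi\tilde\Delta_k\cong\tilde\Delta_k$.

The space $\Hom^*(\tilde\Delta_1,\tilde T)$ is one-dimensional, and is all of $\Hom^*(\Delta_1,T)$. It follows that
\begin{equation}\label{eq:normalise}
\Psi\tilde T\ \text{is the unique lift $\tilde M$ of $\phi(T)$ with }\Hom^*(\tilde\Delta_1,\tilde M)\neq0.
\end{equation}
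In particular, $\Psi\tilde T$ depends only on the isotopy class of $\phi$.

Let $\mathsf K$ be the Grothendieck group of $\Tw\tilde B$, specialised at $q=(-1)^n$. It is a free left $\bZ F$-module on the classes of the standard lifts of $T$, $L_i=L_i^1$ and $N_i$; we drop the tildes for these classes. The Euler form
\[
\chi(\tilde M,\tilde M')=\sum_g\chi\big(\Hom^*(\tilde M,g\tilde M')\big)\,g
\]
descends to $\mathsf K$. It satisfies $\chi(\lambda x,\mu y)=\lambda\chi(x,y)\bar\mu$, where $\bar g=g^{-1}$. The functor $\Psi$ acts on $\mathsf K$ linearly and isometrically.

The specialisation is chosen so that $e$ and $c$ both contribute $+1$ to $\chi$. Therefore
\begin{equation}\label{eq:euler}
\begin{gathered}
\chi(N_i,N_k)=\chi(N_i,T)=\chi(T,N_i)=\chi(L_i,T)=0,\\
\chi(T,T)=1,\qquad\chi(N_i,L_k)=-\chi(L_i,L_k),
\end{gathered}
\end{equation}
and the matrix $\chi(L_i,L_k)$ is unitriangular.

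\begin{proposition}\label{prop:rho}
The formula $\rho(\phi)=\chi(T,\Psi T)$ defines a homomorphism
\[
\rho:\pi_0\Symp_c(X_n)\longrightarrow[F,F].
\]
\end{proposition}

\begin{proof}
Since $\Psi$ fixes the $N_i$, we have $\chi(N_i,\Psi T)=0$. By \eqref{eq:euler},
\[
\Psi T=\lambda T+\sum\mu_iN_i,\qquad\lambda,\mu_i\in\bZ F.
\]
Then $\rho(\phi)=\bar\lambda$, and $1=\chi(\Psi T,\Psi T)=\lambda\bar\lambda$. So the squares of the coefficients of $\lambda$ sum to one, and $\lambda\in\pm F$. For two maps $\phi,\phi'$, the object $\Psi\Psi'\tilde T$ satisfies \eqref{eq:normalise} for $\phi\phi'$. Its coefficient of $T$ is $\lambda'\lambda$, so $\rho$ is multiplicative.

By \eqref{eq:linking}, for suitable shifts,
\[
[\tilde\Delta_1]=-T+L_1-g_1L_2+g_1L_3,\qquad[\tilde\Delta_2]=L_1-L_2+g_2L_3.
\]
So $\Psi$ fixes their difference
\[
d=T+(g_1-1)L_2+(g_2-g_1)L_3.
\]
Let $I\subset\bZ F$ be the augmentation ideal. Since $d\equiv T$ modulo $I\mathsf K$, also $\Psi T\equiv T$ modulo $I\mathsf K$. Thus $\lambda\in F$ and $\mu_i\in I$. Finally
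\[
1=\chi(d,T)=\chi(d,\Psi T)=\bar\lambda+\sum_i\chi\big((g_1-1)L_2+(g_2-g_1)L_3,\ N_i\big)\,\bar\mu_i.
\]
The sum lies in $I^2$, so $\bar\lambda-1\in I^2$. The map $g\mapsto g-1$ induces an isomorphism $F/[F,F]\cong I/I^2$, and hence $\bar\lambda\in[F,F]$.
\end{proof}

\subsection{Conclusion}

We show that $\rho$ is onto. Apply Section \ref{sec:push} with a product K\"ahler form, and with $f_0$ constant outside a half-disc about $s_0$ which contains $p$. For small $\epsilon$, the map $Z_0\to\Sigma$ is an exact Lefschetz fibration with fibre $D^*S^{n-1}$. It is trivial outside the half-disc and has one critical point.

By the handle description of Lefschetz fibrations \cite[Section 6]{GP}, $Z_0$ is Liouville deformation equivalent to $Z$. The cocore $T$ corresponds to the thimble over a short arc from $p$ to a point $s\in\partial\Sigma$ just after $s_0$. Each $\gamma\in[F,F]$ therefore gives $\phi_\gamma\in\Symp_c(Z)$, which we extend by the identity to $X_n$. The equivalence $\cW(X_n,\ff)\simeq\cW(Z,\ff)$ identifies the objects $\phi_\gamma(T)$ on the two sides, so we can compute in $Z$.

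Drag the arc along as $p_t$ moves. The thimbles in $Z_t$ over the resulting arcs all agree near the boundary. So $\phi_\gamma(T)$ is smoothly isotopic, relative to its boundary, to the thimble over the final arc.

The preimage of $\partial Z$ in the universal cover $\tilde Z$ is connected. Let $\tilde\phi_\gamma$ be the lift of $\phi_\gamma$ which is the identity there. It fixes the lifted linking discs. By \eqref{eq:normalise} and Lemma \ref{lem:lift}(iii), the Lagrangian $\tilde\phi_\gamma(\tilde T)$ represents $\Psi\tilde T$ once the $q$-weight is forgotten. It is isotopic, relative to its boundary, to a thimble whose critical point is the translate of that of $\tilde T$ by $\gamma^{\pm1}$. The sign depends only on conventions.

Moving $s$ along $\partial\Sigma$ towards $s_2$ is a positive isotopy of $\partial T$ which converges to the stop. So it is a cofinal wrapping \cite[Section 2]{GPS1}. After the first moment it is disjoint from the boundary of $\phi_\gamma(T)$. Hence $\Hom^*(T,\phi_\gamma T)=HF^*(T^+,\phi_\gamma T)$, where $T^+$ is the thimble with $s$ moved slightly forwards. Modulo two, this gives
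\[
\rho(\phi_\gamma)\equiv\sum_{g\in F}\big(\tilde T^+\cdot g\,\tilde\phi_\gamma(\tilde T)\big)\,g.
\]
In the intersection number of two thimbles, each crossing of their arcs contributes $\pm\chi(S^{n-1})$, which is even. A common critical point contributes $\pm1$. So only $g=\gamma^{\mp1}$ survives, and $\rho(\phi_\gamma)=\gamma^{\mp1}$.

Thus $\rho$ surjects onto the free group $[F,F]\cong\bZ^{*\infty}$, and so it splits. This proves Theorem \ref{thm:main} for $n\geq3$. The case $n=2$ is Theorem \ref{thm:surface} together with Lemma \ref{lem:homotopy}. \qed

\section{Closed manifolds}

Let $S$ be a closed surface of genus two. Put $\pi=\pi_1S$ and $H=H_1(S)\cong\bZ^4$, and let $\hat S\to S$ be the maximal abelian cover. The Torelli group $\mathcal I$ of $S$ is isomorphic to $\bZ^{*\infty}$ \cite{Me}. For the other facts about surfaces used here, see \cite{FM}.

Let $S'$ be a closed surface of genus nine. Choose disjoint curves $c_1,\dots,c_4\subset S'$, where $c_i$ bounds a subsurface of genus $i$. Let a basis of $H$ act on $S'$ by area-preserving Dehn twists in the $c_i$, with disjoint supports. The product form descends to
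\[
M=(\hat S\times S')/H.
\]
Write $\Pi=\pi_1M$ and $K=\pi_1S'$, so that $\Pi/K=\pi$. The monodromy $\pi\to\Out K$ factors through an embedding of $H$. So the centraliser $C$ of $K$ in $\Pi$ maps isomorphically onto $[\pi,\pi]$. The first half of the next proof is in the style of Johnson's work on multiple fibrings \cite{Jo}.

\begin{lemma}\label{lem:closed}
Every automorphism $\alpha$ of $\Pi$ preserves $K$, and acts on $H$ by $\pm1$.
\end{lemma}

\begin{proof}
Suppose that the image of $\alpha K$ in $\pi$ is non-trivial. It is finitely generated and normal, so has finite index. The image of $\alpha C$ centralises it, so is trivial. Thus $\alpha C$ is a non-trivial normal subgroup of $K$, and its centraliser in $K$ is trivial. For $g\in\alpha K$ and $k\in K$, the commutator $[g,k]$ lies in $K$ and centralises $\alpha C$, so it is trivial. Hence $\alpha K\subset C$. But the image of $C$ in $\pi$ has infinite index, a contradiction. So $\alpha K\subset K$, and the same holds for $\alpha^{-1}$.

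The class of $\alpha|_K$ in the extended mapping class group $\Out K$ normalises $H$, and acts on it as $\alpha$ does. It therefore permutes the curves $c_i$. These have distinct topological types, so each is preserved. The four twists are then all fixed or all inverted.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:closed}]
The elements of $\Out\pi$ acting on $H$ by $\pm1$ form the group $\mathcal I\times\bZ/2$, the second factor being generated by the central hyperelliptic involution. Since $\pi_1(M\times W)=\Pi$, Lemma \ref{lem:closed} gives a homomorphism
\[
\pi_0\Symp(M\times W)\longrightarrow\Out\Pi\longrightarrow\mathcal I\times\bZ/2\longrightarrow\mathcal I.
\]
Represent a class in $\mathcal I$ by an area-preserving map $\beta$. As $\beta$ acts trivially on $H$, a lift $\hat\beta$ to $\hat S$ commutes with the deck group. So $\hat\beta\times\id\times\id$ descends to a symplectomorphism of $M\times W$, which maps to $[\beta]$. The homomorphism is therefore onto the free group $\mathcal I$, and splits.
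\end{proof}

\end{document}
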